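# Superpolynomial Query Lower Bounds for Monomer-Dimer Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z(G,\lambda)$ be the monomer-dimer partition function of a graph with $n$ vertices and maximum degree $\Delta$. Lelarge and Zhou estimated $\log Z(G,\lambda)$ within $\epsilon n$ using a number of queries independent of $n$ but exponential in $\sqrt\Delta$. We prove that, at any fixed $\lambda>0$, no randomized algorithm achieves this with $\mathrm{poly}(\Delta,1/\epsilon)$ queries: for $\epsilon=1/\Delta$, it needs $\Delta^{\Omega(\log\log\Delta)}$ of them. The same holds for the average size and the entropy of a random matching. For the probability that a given vertex is unmatched, we show that the query complexity at constant accuracy is $\Delta^{\Theta(\log\Delta)}$, with the lower bound holding on forests. In particular, random matchings cannot be sampled locally with $\mathrm{poly}(\Delta,\log n)$ queries. All four quantities can be estimated with $\tilde O(\sqrt\Delta/\epsilon)$ quantum queries, so counting matchings admits a superpolynomial quantum speedup in this model.

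## 1 Introduction

Many parameters of a graph of maximum degree $\Delta$ can be estimated within $\epsilon n$ by inspecting a part of the graph whose size does not depend on $n$. A central question is when this size can be made polynomial in $\Delta$ and $1/\epsilon$. Polynomial bounds are known for maximal matchings and maximal independent sets [10, 20]. For the size of a maximum matching, the question stayed open until Behnezhad, Roghani and Rubinstein proved a $\Delta^{\Omega(1/\epsilon)}$ lower bound [3], which Cohen and Roghani matched on bipartite graphs [8]. We answer the question for the problem of counting matchings.

Let $G$ be a simple graph with $n$ vertices. Given an activity $\lambda>0$, the monomer-dimer system gives each matching $M$ the probability $\lambda^{|M|}/Z(G,\lambda)$, where $Z(G,\lambda)=\sum_M\lambda^{|M|}$. Thus $Z(G,1)$ is the number of matchings. We write $E(G,\lambda)$ for the mean of $|M|$, $S(G,\lambda)$ for the entropy of $M$, and $p_{G,\lambda}(v)$ for the probability that $M$ leaves $v$ uncovered. The last quantity is called the *marginal* at $v$.

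This system has no phase transition [14]. Its partition function has a randomized polynomial-time approximation scheme on all graphs [15], and a deterministic one for bounded degree [2]. Lelarge and Zhou [16] used correlation decay to estimate the four quantities above with $(1/\epsilon)^{\tilde O(\sqrt\Delta)}$ queries. Their lower bound for $\log Z$ is $\Omega(1/\epsilon^2)$. They also proved a nearly matching lower bound for the marginal, but only for algorithms that never err. The lower bound of [3] concerns the limit $\lambda\to\infty$ and does not apply at a fixed activity.

Recent work has removed the degree from several global results. At fixed activity, the system is spectrally independent with a constant that does not depend on $\Delta$ [7]. On every graph, Glauber dynamics mixes in near-linear time [17], and $Z$ can be approximated deterministically in quasi-polynomial time [19]. One might therefore expect local algorithms with a polynomial dependence on $\Delta$. We show that they do not exist.

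We use the model of [16]. An algorithm knows $n$, $\Delta$, $\lambda$ and $\epsilon$. It may query the degree $\mathcal D(v)$ or the $i$-th neighbor $\mathcal N(v,i)$ of any vertex. It is an *$\epsilon$-approximation algorithm* if, on every input, its additive error is at most $\epsilon$ with probability at least $2/3$. Its query complexity is the largest number of queries it makes on any input. Throughout, $\lambda$ is fixed and $\Delta$ is large.

Our main contribution (Theorem 5) is that any $\epsilon n$-approximation algorithm for $\log Z(G,\lambda)$ needs $k^{\Omega(\log\log k)}$ queries, where $k=\min(\Delta,1/\epsilon)$. For the marginal we prove the stronger bound $\Delta^{\Omega(\log\Delta)}$ (Theorem 1), which is tight up to the constant in the exponent (Proposition 4). We do not obtain a tight bound for $\log Z$: at $\epsilon=1/\Delta$, the exponent of $\Delta$ lies between orders $\log\log\Delta$ and $\log\Delta$.

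These lower bounds fail for quantum algorithms, for which $\tilde O(\sqrt\Delta/\epsilon)$ queries suffice (Theorem 12). General quantum methods for partition functions give polynomial speedups [18]. In the adjacency-list model, Ben-David et al. [4] obtained an exponential speedup for a graph property designed for that purpose. Our separation is smaller, but it holds for a classical counting problem.

Both lower bounds come from composing gates. Marginals range over a factor $\Delta^{\Theta(1)}$. A gate passes a hidden bit on to the next stage, uses up only a constant factor of this range, and multiplies the cost of finding the bit by an unbounded factor. We can therefore stack $\Theta(\log\Delta)$ gates. Composing gates whose value depends on the parity of hidden levels is an idea of Zhan, Kimmel and Hassidim [21], who used it for NAND trees. A ladder of hidden vertex classes also underlies [3]. Our first gate uses Gaussian increments to defeat binary search. Our second gate remains hard when the graph can be explored in every direction, which a bound for $\log Z$ requires.

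Section 2 treats the marginal, Section 3 the partition function, and Section 4 the average size and the entropy. Section 5 gives the applications to local sampling and to quantum algorithms. Three longer proofs are in the appendices.

## 2 Local Computation of the Marginals

We omit $\lambda$ from the notation when it is clear. Splitting matchings according to the partner of $v$ gives
$$p_G(v)=\frac{Z(G-v)}{Z(G)}=\frac1{1+\lambda\sum_{u\sim v}p_{G-v}(u)}.\tag{1}$$
Unfolding this recursion produces Godsil's *path-tree* [12]. Its nodes are the simple paths starting at $v$, and the children of a path are its extensions by one edge.

Let $A$ be the adjacency matrix of this tree, and let $e$ be the indicator vector of its root. By the Schur complement formula, the root entry of $(I+i\sqrt\lambda A)^{-1}$ obeys the recursion (1). Taking real parts,
$$p_{G,\lambda}(v)=\langle e,(I+\lambda A^2)^{-1}e\rangle.\tag{2}$$
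Moreover $A=W+W^{\top}$, where $W$ sends a node to the sum of its children. Since $W^\top W$ is diagonal with entries at most $\Delta$, we have $\|A\|\le2\sqrt\Delta$.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. For every $\lambda>0$ and $\Delta\ge\Delta_0(\lambda)$, any $\frac13$-approximation algorithm for $p_{G,\lambda}(v)$ makes at least $\Delta^{c\log\Delta}$ queries in expectation on some forest with maximum degree at most $\Delta$ and $\log n\le\Delta^{1/4}$.*

To describe the hard instances, set
$$D=\Delta-1,\qquad \ell=\lfloor D^{1/20}\rfloor,\qquad T=\ell^4,\qquad \sigma^2=2\ell^3,\qquad h=\lfloor\log_{64}\ell\rfloor .$$
A *gate* is a complete $D$-ary tree of depth $2T$. Given a sign at its root, it assigns random signs to its leaves as follows. Attach independent standard Gaussians $g_w$ to its non-root vertices, and further ones $g'_z$ to its leaves. Let $z_t$ be the ancestor of the leaf $z$ at depth $t$. Then $z$ receives the sign of
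$$\sum_{t=1}^Tg_{z_{2t}}+\sigma g'_z\quad\text{if the root is }+,\qquad\qquad \sum_{t=1}^Tg_{z_{2t-1}}+\sigma g'_z\quad\text{if the root is }-.$$

Fix a sign $b$. Start from a vertex $r$ with $\lceil\sqrt{D/\lambda}\,\rceil$ children, all of sign $b$. These children form *stage $h$*. For $j=h,\dots,1$, make each vertex of stage $j$ the root of an independent gate, and let the leaves of these gates form stage $j-1$.

Finally, attach $d_\pm$ pendant vertices to each vertex of stage $0$ with sign $\pm$. The integers $d_\pm\le D$ are chosen so that
$$\frac{\sqrt{\lambda D}}{1+\lambda d_+}\in[\ell,2\ell],\qquad \frac{\sqrt{\lambda D}}{1+\lambda d_-}\in\Big[\frac1{2\ell},\frac1\ell\Big].\tag{3}$$
We reserve $D$ possible pendant vertices for each vertex of stage $0$ and leave the unused ones isolated. The vertex set is then fixed, and $\log n=O(Th\log D)\le\Delta^{1/4}$. Each oracle query can be answered by reading at most one sign of stage $0$.

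Under the recursion (1), a gate with root $+$ roughly computes the arithmetic mean of the values at its leaves. A gate with root $-$ roughly computes their harmonic mean. This leads to the next lemma, proved in Appendix A.

**Lemma 2.** *With probability $1-o(1)$ as $D\to\infty$, we have $p_G(r)=o(1)$ if $b=+$, and $p_G(r)=1-o(1)$ if $b=-$.*

On the other hand, a few leaves say almost nothing about the root of a gate.

**Lemma 3.** *An algorithm that reads $q$ signs of stage $j$ in expectation can be simulated exactly by one that reads at most $2q/\ell$ signs of stage $j+1$ in expectation.*

*Proof.* Consider $k\le\ell$ distinct leaves of one gate. Their signs are those of a centered Gaussian vector, with covariance $\Sigma_+$ or $\Sigma_-$ according to the root. Both matrices have diagonal $T+\sigma^2$ and dominate $\sigma^2I$. For two leaves whose last common ancestor has depth $d$, the respective entries are $\lfloor d/2\rfloor$ and $\lceil d/2\rceil$.

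Hence $\|\Sigma_+-\Sigma_-\|\le\ell$. With $\kappa=1+\ell/\sigma^2$, this gives
$$\Sigma_-\preceq\kappa\Sigma_+\preceq\kappa^2\Sigma_- .$$
The density of $N(0,\kappa\Sigma_+)$ is therefore at least $\kappa^{-k}$ times that of $N(0,\Sigma_-)$ at every point. Scaling does not change signs, and the roles of $+$ and $-$ can be exchanged. So the two probabilities of any sign pattern agree up to a factor $\kappa^\ell\le e^{1/(2\ell)}$.

Suppose that fewer than $\ell$ leaves of a gate have been read. Let $\pi_+$ and $\pi_-$ be the conditional probabilities, under the two root signs, that a new leaf is positive. They agree up to a factor $e^{1/\ell}$, so $|\pi_+-\pi_-|\le1/\ell$.

The simulator draws a uniform $\xi\in[0,1]$ and answers $+$ exactly when $\xi$ is below the correct one of these two numbers. It needs to read the root only when $\xi$ falls between them. If more than $\ell$ leaves of a gate are requested, it reads the root in any case. Once the root is known, it samples from the exact conditional law. Each of the two causes of reading a root contributes at most $q/\ell$ in expectation. ∎

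*Proof of Theorem 1.* Suppose that the algorithm makes at most $Q$ queries in expectation on each of our forests. Apply Lemma 3 $h$ times. The resulting simulator reads a sign of stage $h$ with probability at most $Q(2/\ell)^h$, and until it does so its behavior is independent of $b$.

By Lemma 2, the output laws for $b=+$ and $b=-$ are at total variation distance at least $1/3-o(1)$. Hence $Q\ge\frac14(\ell/2)^h=\Delta^{\Omega(\log\Delta)}$. ∎

The exponent in Theorem 1 has the right order, as shown by the following proposition. Its proof, in Appendix B, combines two known ideas: the linearization of smooth game recursions by Grill et al. [13], and extrapolation inside a zero-free region [1, 19].

**Proposition 4.** *Let $R=2+\Delta+\lambda\Delta$. There is an $\epsilon$-approximation algorithm for $\log p_{G,\lambda}(v)$, and hence for $p_{G,\lambda}(v)$, with query complexity $R^{O(\log R)}\epsilon^{-O(1)}$.*

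## 3 Hardness of Approximating the Partition Function

By (1), $\log Z(G,\lambda)$ is a sum of $n$ terms of the form $-\log p_H(v)$, where $H$ is an induced subgraph. Sampling these terms as in [16] and using Proposition 4 gives an $\epsilon n$-approximation with $\Delta^{O(\log\Delta)}\epsilon^{-O(1)}$ queries.

Theorem 1 gives no lower bound for this problem, because the hidden sign affects a negligible fraction of the forest. We need a different construction.

**Theorem 5.** *There is an absolute constant $c>0$ with the following property. Let $\lambda>0$ and $k=\min(\Delta,1/\epsilon)\ge k_0(\lambda)$. Any $\epsilon n$-approximation algorithm for $\log Z(G,\lambda)$ on simple bipartite graphs of maximum degree at most $\Delta$ has query complexity at least $k^{c\log\log k}$.*

In this section and in Appendix C, we set
$$D=\lfloor k/2\rfloor,\qquad \delta=1/\lceil D^{1/10}\rceil,\qquad h=\lfloor\tfrac1{300}\log_2D\rfloor,\qquad m=\lceil D^{3/4}\rceil,\qquad \eta_j=\delta4^{-j}.$$

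The building block is a family of random variables that depends on a linear order but hides it from pairs. Take an ordered alphabet with $s\in\{2,3\}$ symbols and a rate $0\le\rho\le\delta$. A *star* consists of a center $X$ and emissions $Y_1,\dots,Y_D$, which are independent given $X$. An emission equals each symbol larger than $X$ with probability $\rho$, and otherwise equals $X$.

The law $\mu$ of $X$ is chosen so that each emission is uniform. Numbering the symbols by rank, this means
$$\mu_i\,(1-(s-i)\rho)+\rho\sum_{l<i}\mu_l=1/s\qquad(1\le i\le s).\tag{4}$$
This triangular system gives $\mu_i=1/s+O(\rho)$, and summing its equations gives $\sum_i\mu_i=1$.

**Lemma 6.** *(a) The joint law of two emissions does not depend on the order.*

*(b) Given that some variables of a star, including at least one emission, all equal $a$, any further variable equals $a$ with probability at least $1-5\rho$.*

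*Proof.* If $a<a'$ and $Y_1=a$, then $X<a'$. So $\Pr(Y_1=a,Y_2=a')=\rho/s$. By exchangeability, the same holds for $a>a'$. Since each emission is uniform, this proves (a).

For (b), we have $\Pr(X\ne a\mid Y_1=a)\le3\rho$. Observing further variables equal to $a$ only lowers this probability. Given $X=a$, an emission differs from $a$ with probability at most $2\rho$. ∎

We use three orders on $\{-,0,+\}$:
$$\prec_0:\ -<0<+,\qquad\quad\prec_+:\ -<+<0,\qquad\quad\prec_-:\ 0<-<+.$$
Let $\theta\in\{0,1\}$ be the hidden bit. The *profile* of a left vertex consists of $h+1$ stars with centers $x_h,\dots,x_0$, generated in this order:

- star $h$ has alphabet $\{-,+\}$, order $-<+$, and rate $\theta\eta_h$;
- for $j<h$, star $j$ has alphabet $\{-,0,+\}$, order $\prec_{x_{j+1}}$, and rate $\eta_j$.

The profile of a right vertex is generated in the same way, with every order reversed. The vector $x=(x_0,\dots,x_h)$ is the *type* of the vertex.

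Each vertex has $D$ ports. The *label* of port $i$ is the vector formed by the $i$-th emissions of the $h+1$ stars. Each coordinate of a label is uniform given the higher stars, so the whole label is uniform.

All these probabilities are rational. Let $N$ be a large multiple of their denominators, for both values of $\theta$. We build the graphs in three steps.

1. Take $N$ left and $N$ right vertices. On each side, assign profiles uniformly at random, subject to each profile having exactly its expected frequency.
2. For each label, join the left and right ports carrying it by a uniformly random bijection, and then merge parallel edges. The result is the *core*.
3. Call a vertex an *anchor* if it is a right vertex with $x_0=+$ or a left vertex with $x_0=-$. Obtain $G$ by attaching $m$ pendant vertices to each anchor, and $G'$ by attaching $2m$.

As before, we reserve $2m$ possible pendant vertices for every core vertex. Both graphs then have $n=2N(2m+1)$ vertices and maximum degree at most $2D\le\Delta$. Exchanging the two sides and negating every symbol preserves the construction. We call this *mirror symmetry*.

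The *level* and the *sign* of a type or label are the position and the value of its first nonzero coordinate. Let $C$ consist of the positive right vertices and the negative left vertices of the core.

**Lemma 7.** *The set $C$ is a vertex cover of $G$ and of $G'$. Its size is $2N\pi_\theta$, where $\pi_1-\pi_0\ge D^{-0.12}$.*

*Proof.* Let $x$ be a positive left type of level $j$, and let $y$ be one of its labels. Let $j'\ge j$ be the last position of the run of $+$ symbols starting at $j$.

For $i<j'$, both $x_i$ and $x_{i+1}$ lie in $\{0,+\}$. Thus $-$ is the smallest symbol for star $i$, and $y_i\ne-$. For star $j'$, the symbol $+$ is the largest, so $y_{j'}=+$. Hence $y$ is positive.

By mirror symmetry, negative right vertices have only negative labels. So no edge joins a positive left vertex to a negative right vertex. Since $C$ also contains all anchors, it is a vertex cover.

By mirror symmetry again, $\pi_\theta$ is the probability that a right vertex is positive. Condition on $x_j=a$. Let $z_j(a)$ be the probability that $x_0=\dots=x_{j-1}=0$. Let $g_j(a)$ be the probability that one of these coordinates is nonzero and the first such is $+$. Neither depends on $\theta$, and $z_j(a)=(1+O(\delta))3^{-j}$. Also,
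$$g_{j+1}(a')=\sum_a\Pr(x_j=a\mid x_{j+1}=a')\,\big(g_j(a)+\mathbf 1_{a=+}\,z_j(a)\big).$$
The conditional probabilities are $1/3+O(\delta)$. So the oscillation $\omega_j=\max g_j-\min g_j$ satisfies $\omega_0=0$ and $\omega_{j+1}\le O(\delta)(\omega_j+3^{-j})$. It follows that $\omega_j=O(\delta3^{-j})$, and therefore
$$\Pr(\text{positive}\mid x_h=+)-\Pr(\text{positive}\mid x_h=-)=(1+O(\delta))3^{-h}.$$
By (4), a right vertex has $x_h=+$ with probability $1/(2-2\theta\eta_h)$. Thus $\pi_1-\pi_0\ge\frac14\delta12^{-h}\ge D^{-0.12}$. ∎

The next proposition says that a random matching is almost as large as this cover, and that the partition function detects it. The proof is in Appendix C.

**Proposition 8.** *For $N$ large, the following hold with probability at least $0.99$. Both $E(G,\lambda)$ and $E(G',\lambda)$ equal $|C|+O(ND^{-1/8})$, and*
$$\log Z(G',\lambda)-\log Z(G,\lambda)=(2\log2)\,(|C|-N)+O(ND^{-1/8}).$$

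It remains to show that $\theta$ is hard to find. We first pass to a *forest model*, made of infinitely many bipartite $D$-regular infinite trees. In each tree, a root edge receives a uniform label. Moving away from this edge, each vertex receives a profile conditioned on the label of its parent edge.

The probability of a configuration on a finite subtree is the product of the profile probabilities, divided by the probabilities of the shared labels. This expression factorizes over the coordinates. So the coordinates can be generated on the whole forest in the order $h,h-1,\dots,0$. Coordinate $j<h$ is then a tree of stars in which neighbors share an emission and the orders are specified by the field $x_{j+1}$. The bit $\theta$ is used only to generate coordinate $h$.

**Lemma 9.** *Let $j<h$. An algorithm that reads at most $q$ values of $x_j$ can be simulated exactly by one that reads only values of $x_{j+1}$. For every fixed field $x_{j+1}$ and every $r\ge1$, the simulator reads $r$ or more values with probability at most $48^q(5\delta)^r$.*

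*Proof.* Fix the coins of the algorithm. The simulator stores coordinate $j$ of the labels on all paths from the root edges to the queried vertices, together with the answers given so far. To answer a new query, it extends these labels along the new path and then samples the center at the end of the path.

Each of these steps is a *draw* at some vertex $w$. It samples one more variable of the star of $w$, conditioned on the variables of that star already known. By the Markov property of the tree, this is the correct conditional law.

Call a draw *free* if it samples an emission when only the parent emission is known. By Lemma 6(a), a free draw does not require the order. Each query causes at most two other draws: one where the new path leaves the explored subtree, and one for the center.

Attach an independent uniform variable $\xi_{w,i}\in[0,1]$ to the $i$-th draw at $w$. By Lemma 6(b), every draw can be implemented so as to obey the following rule, whatever the order: if all known variables at $w$ equal $a$ and $\xi_{w,i}>5\delta$, return $a$. The simulator therefore reads $x_{j+1}(w)$ only if $w$ has a non-free draw and some draw at $w$ has $\xi_{w,i}\le5\delta$.

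Let $\mathcal R$ be the set of all draws $(w,i)$ made at vertices that have a non-free draw. Each vertex has at most one free draw, so $|\mathcal R|\le4q$. The set $\mathcal R$ is determined by the sequence of answers, so it belongs to a fixed family of at most $3^q$ sets.

If $r$ values are read, then $\mathcal R$ has a subset of size $r$ on which $\xi\le5\delta$. A union bound shows that this has probability at most $3^q\,2^{4q}(5\delta)^r$. ∎

*Proof of Theorem 5.* Suppose that an algorithm makes at most $Q$ queries. Run it a constant number of times on $G$ and on $G'$, take medians, and subtract. Since $\epsilon n=O(ND^{-1/4})$, Lemma 7 and Proposition 8 show that this determines $\theta$ with probability at least $0.9$, using $O(Q)$ queries.

Let $\ell=\lfloor\frac18\log\frac1{5\delta}\rfloor$. We show that $\ell^h$ queries are not enough for this task.

Fix $D$ and let $N\to\infty$. Each label is carried by $\Theta(N)$ ports. So, with probability $1-o(1)$, the exploration meets no parallel edges, and every newly followed edge leads to an untouched vertex. The name and the entry port of that vertex are asymptotically uniform. Its profile is asymptotically a fresh one, conditioned on the label of the entry port. An untouched vertex queried by name has an asymptotically independent profile.

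Up to total variation distance $o(1)$, uniformly over algorithms, the exploration can thus be simulated in the forest model. Each query requires at most one value of $x_0$, namely the one telling whether a vertex is an anchor.

By the choice of $\ell$, we have $48^{\ell}\le(5\delta)^{-1/2}$. Apply Lemma 9 for $j=0,\dots,h-1$, with $q=\ell^{h-j}$ and $r=\ell^{h-j-1}$, and stop each simulator before its $r$-th read. Each application changes the output law by at most $(5\delta)^{r/2}\le\sqrt{5\delta}$.

The last simulator reads nothing, so its output is independent of $\theta$. Since $h\sqrt{5\delta}\to0$ as $D\to\infty$, the success probability is less than $0.9$. Hence $Q=\Omega(\ell^h)=k^{\Omega(\log\log k)}$. ∎

## 4 Hardness of Approximating Matching Statistics

The same graphs are hard for the two other quantities studied in [16].

**Corollary 10.** *The lower bound of Theorem 5 also holds for $\epsilon n$-approximation algorithms for $E(G,\lambda)$ and for $S(G,\lambda)$.*

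*Proof.* By Lemma 7 and Proposition 8, an estimate of $E(G,\lambda)$ determines $\theta$. For the entropy, we have $S=\log Z-E\log\lambda$. Proposition 8 then gives
$$S(G',\lambda)-S(G,\lambda)=(2\log 2)(|C|-N)+O_\lambda(ND^{-1/8}),$$
which also determines $\theta$. The proof of Theorem 5 now applies unchanged. ∎

## 5 Applications to Local Sampling and Quantum Algorithms

A local sampler, in the sense of [5], answers questions about a large random object without generating all of it. For matchings, the simplest such question is whether a given vertex is covered.

**Corollary 11.** *Suppose that an algorithm, given $v$, outputs a bit whose mean is within $1/4$ of $p_{G,\lambda}(v)$. Then its worst-case expected number of queries is not bounded by any polynomial in $\Delta$ and $\log n$, even on forests.*

*Proof.* Averaging a constant number of runs gives a $\frac13$-approximation algorithm. The forests of Theorem 1 have $\log n\le\Delta^{1/4}$. ∎

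Thus near-linear mixing on all graphs [17] does not yield a local sampler with polynomial dependence on the degree.

We now allow $\mathcal D$ and $\mathcal N$ to be queried in superposition. Formula (2) can then be evaluated by a quantum walk on the path-tree, in the spirit of the NAND tree algorithm of Farhi, Goldstone and Gutmann [9].

**Theorem 12.** *For every fixed $\lambda>0$, there is a quantum $\epsilon$-approximation algorithm for $p_{G,\lambda}(v)$ with query complexity $\tilde O(\sqrt\Delta/\epsilon)$. There are quantum $\epsilon n$-approximation algorithms for $\log Z(G,\lambda)$, $E(G,\lambda)$ and $S(G,\lambda)$ with the same query complexity.*

*Proof.* We use two standard facts.

- If a Hermitian matrix $H$ is the top-left block of a unitary $U$, then the Chebyshev polynomial $T_j(H)$ is the top-left block of a circuit using $U$ or $U^{-1}$ a total of $j$ times [11].
- The acceptance probability of a circuit can be estimated within $\epsilon$ with $O(1/\epsilon)$ uses of the circuit and its inverse [6].

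Store a path as the list of its vertices and neighbor indices. To extend it, prepare a uniform superposition of indices $i\le\Delta$ in the first blank position, and write the $i$-th neighbor of the last vertex there. Raise a flag if that neighbor does not exist or is already on the path.

This circuit uses $O(1)$ queries and has $W/\sqrt\Delta$ as a block. Averaging it with its inverse, by means of one control qubit, gives $H=A/(2\sqrt\Delta)$ as a block.

Let $a=\sqrt{1+4\lambda\Delta}$ and $\rho=(a-1)/(a+1)$. The Poisson kernel identity gives
$$\frac1{1+4\lambda\Delta y^2}=\frac1a\sum_{j\in\mathbb Z}(-\rho)^{|j|}\,T_{2|j|}(y)\qquad(-1\le y\le1).$$
The absolute values of the coefficients sum to $1$, and the series can be cut at $|j|=O(a\log(1/\epsilon))$. Choose $j$ according to these weights, apply the Hadamard test to $\langle e,T_{2|j|}(H)e\rangle$, and multiply the outcome by $(-1)^j$.

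By (2), this produces a $\pm1$ variable whose mean is within $\epsilon/2$ of $p_{G,\lambda}(v)$, using $\tilde O(\sqrt\Delta)$ queries. Amplitude estimation proves the first claim.

Since $E(G,\lambda)=\frac12\sum_v(1-p_{G,\lambda}(v))$, choosing $v$ uniformly inside the circuit estimates $E$. Next,
$$\log Z(G,\lambda)=\int_0^\lambda E(G,s)\,\frac{ds}s .$$
As $E(G,s)\le s\Delta n/2$, the range $s\le\epsilon/\Delta$ contributes at most $\epsilon n/2$. On the remaining range, we also choose $\log s$ uniformly from a fine grid inside the circuit, which costs a logarithmic factor. Finally, $S=\log Z-E\log\lambda$. ∎

At $\epsilon=1/\Delta$, the logarithm of the number of matchings can therefore be estimated with $\tilde O(\Delta^{3/2})$ quantum queries, while it requires $\Delta^{\Omega(\log\log\Delta)}$ classical ones. For a marginal at constant accuracy, the two bounds are $\tilde O(\sqrt\Delta)$ and $\Delta^{\Theta(\log\Delta)}$.

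## A Proof of Lemma 2

For a vertex $v$ of a gate, let $y_v$ be $\sqrt{\lambda D}$ times the marginal of $v$ in the subtree rooted at $v$. By (1), above stage $0$,
$$\frac1{y_v}=\frac1{\sqrt{\lambda D}}+\frac1D\sum_{u\text{ child of }v}y_u .\tag{5}$$
If the children have values in $[1/K,K]$, then $y_v\in[1/(K+(\lambda D)^{-1/2}),K]$. There are only $2Th=o(\sqrt D)$ levels, so (3) shows that $y_v\in[1/(4\ell),4\ell]$ always.

Let $\mathcal F_v$ be generated by the Gaussians attached to $v$ and its ancestors. Define idealized values by $\bar y_v=y_v$ at stage $0$, and by
$$1/\bar y_v=\mathbb E[\bar y_u\mid\mathcal F_v]$$
above it, where $u$ is any child of $v$. These values lie in $[1/(2\ell),2\ell]$. At stage $j$, the value $\bar y_v$ depends only on the sign of $v$. Call it $a_j$ for $+$ and $b_j$ for $-$.

In a gate with root $+$, the Gaussians at odd depths are unused. So the idealized value at an even depth is the conditional mean of the value two levels below. This gives
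$$a_{j+1}=(a_j+b_j)/2\ge a_j/2.$$

In a gate with root $-$, the same reasoning applies to the reciprocals, except at the last level. For a leaf $z$, let $\Gamma=\sum_tg_{z_{2t-1}}$. Then
$$\frac1{b_{j+1}}=\mathbb E\left[\frac1{\mathbb E[\bar y_z\mid\Gamma]}\right].$$
The event $\Gamma\le-\sqrt T/2$ has probability at least $1/4$. On this event, $z$ is positive with conditional probability at most $e^{-T/(8\sigma^2)}=e^{-\ell/16}$. Hence $\mathbb E[\bar y_z\mid\Gamma]\le b_j+2\ell e^{-\ell/16}\le2b_j$, and so $b_{j+1}\le8b_j$.

Since $8^h\le\sqrt\ell$, we conclude that $a_h\ge\sqrt\ell$ and $b_h\le1/\sqrt\ell$.

We now compare $y$ with $\bar y$. Let $\gamma=D^{-1/3}$. Call a vertex $v$ at height $i$ above stage $0$ *bad* if $|\log(y_v/\bar y_v)|>24i\ell^2\gamma$. We show by induction on $i$ that $\Pr(v\text{ is bad}\mid\mathcal F_v)\le\gamma$.

Given $\mathcal F_v$, the subtrees of the children are independent and identically distributed. By Hoeffding's inequality, with probability at least $1-3e^{-2\gamma^2D}\ge1-\gamma$, both of the following hold:

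- at most $2\gamma D$ children are bad;
- the average of $\bar y_u$ over the children is within $2\ell\gamma$ of $1/\bar y_v$.

In that case, writing $t=24(i-1)\ell^2\gamma$, equation (5) gives
$$e^{-t}(1-12\ell^2\gamma)\le\bar y_v/y_v\le e^{t}(1+22\ell^2\gamma).$$
So $v$ is not bad, which completes the induction.

We have $24(2Th)\ell^2\gamma=o(1)$. By Markov's inequality, with probability at least $1-\sqrt\gamma$, all but a fraction $\sqrt\gamma$ of the children of $r$ satisfy $y_u=(1+o(1))\bar y_u$. Since $\ell\sqrt\gamma=o(1)$, the average of their values tends to infinity if $b=+$, and to zero if $b=-$. By (1), $1/p_G(r)-1$ is $1+o(1)$ times this average. ∎

## B Proof of Proposition 4

For a node $a$ of the path-tree, let $L_a(s)$ be minus the logarithm of its marginal in its own subtree, at activity $e^s\le\lambda$. Then $0\le L_a(s)\le\log R$, and
$$L_a=\log\Big(1+\sum_{b\text{ child of }a}e^{s-L_b}\Big).$$
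Let $Q(s,\epsilon)\ge1$ bound the number of queries needed to estimate $L_a(s')$ within $\epsilon$, for any $a$ and any $s'\le s$. Taking medians makes failure probabilities polynomially small at a logarithmic cost.

We first show that accuracy can be improved at a fixed activity:
$$Q(s,\epsilon)\le(R/\epsilon)^{O(1)}\,Q\big(s,\sqrt{\epsilon/R}\,\big).\tag{6}$$
Suppose that each node $b$ has an estimate $\hat L_b\in[0,\log R]$ with error at most $\gamma=\sqrt{\epsilon/R}$. These estimates are computed when first needed and then stored. Put
$$\pi_{ab}=\frac{e^{s-\hat L_b}}{1+\sum_{b'}e^{s-\hat L_{b'}}},\qquad c_a=\log\Big(1+\sum_be^{s-\hat L_b}\Big)+\sum_b\pi_{ab}\hat L_b .$$
The second derivative of $z\mapsto\log(1+\sum_be^{s-z_b})$ in a direction $d$ is the variance of a variable bounded by $\|d\|_\infty$. Taylor's formula therefore gives
$$\Big|L_a-c_a+\sum_b\pi_{ab}L_b\Big|\le\gamma^2/2 .$$

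Consider the walk $a=a_0,a_1,\dots$ with transition probabilities $\pi$, which stops with the remaining probability. It stops at each step with probability at least $1/R$. Thus $\mathbb E\sum_t(-1)^tc_{a_t}$ is within $R\gamma^2/2=\epsilon/2$ of $L_a$.

Since $0\le c_a\le2\log R$, it suffices to average $(R/\epsilon)^{O(1)}$ walks, each cut after $O(R\log(R/\epsilon))$ steps. Only $(R/\epsilon)^{O(1)}$ estimates $\hat L_b$ are requested, so all of them are accurate with high probability. This proves (6).

Next we increase the activity. Let
$$d=\lceil\log_{11}R\rceil+2,\qquad\Lambda=11^d,\qquad\epsilon_0=\Lambda^{-4},\qquad2\tau=11^{-5}.$$
Fix $s_0\le\log\lambda$, and take a complex $s$ with $|s-s_0|\le1$. By (2), the marginal is an average of numbers $1/(1+e^sy^2)$ with $|y|\le2\sqrt\Delta$. Each has argument in $[-1,1]$ and modulus in $[1/(11R),1]$. So $L_a$ is analytic on this disk and bounded there by $\log R+5$. By Cauchy's estimates, its Taylor polynomial of degree $d$ at $s_0$ has error at most $\epsilon_0$ within distance $2\tau$ of $s_0$.

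Estimate $L_a$ within $\epsilon_0$ at the points $s_0-\tau-i\tau/d$, for $0\le i\le d$, and evaluate the interpolating polynomial at $s_0$. The absolute values of the Lagrange weights sum to at most
$$\sum_{i=0}^d\frac{(2d)^d}{i!\,(d-i)!}\le(4e)^d\le\Lambda .$$
The error at $s_0$ is thus at most $2\Lambda\epsilon_0\le\sqrt{\epsilon_0/R}$. Together with (6), this gives
$$Q(s_0,\epsilon_0)\le R^{O(1)}\,Q(s_0-\tau,\epsilon_0).$$

When $e^s\le\epsilon_0/\Delta$, the estimate $0$ is accurate enough. We reach $s=\log\lambda$ from there in $O(\log R)$ steps, so $Q(\log\lambda,\epsilon_0)\le R^{O(\log R)}$.

Finally, if $\epsilon<\epsilon_0$, then $\sqrt{\epsilon/R}\ge\epsilon^{5/8}$. Iterating (6) until the required accuracy reaches $\epsilon_0$ costs a further factor $\epsilon^{-O(1)}$. ∎

## C Proof of Proposition 8

Give the pendant edges of $G'$ the activity $s\lambda$, where $s\in[1/2,1]$, and keep the activity $\lambda$ on the core. Let $Z(s)$ be the resulting partition function. Only the total pendant activity at each anchor matters for $Z(s)$ and for the law of $|M|$. So $s=1/2$ corresponds to $G$ and $s=1$ to $G'$.

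We fix $s$, write $p_v$ for the marginals, and write $w_{uv}$ for the probability that $uv\in M$. Then $p_v+\sum_uw_{uv}=1$, and $w_{uv}=\lambda p_v\,p_{G'-v}(u)$ for core edges.

**Lemma 13.** *Let $H$ be a graph with edge activities at most $\lambda$, and set $p_{H-v}(v)=0$. Then*
$$\sum_a|p_H(a)-p_{H-v}(a)|\le1,\qquad\text{and}\qquad\Big|\frac1{p_H(u)}-\frac1{p_{H-v}(u)}\Big|\le\lambda\quad(u\ne v).$$

*Proof.* For $a\ne v$, conditioning on the partner of $v$ gives
$$p_H(a)-p_{H-v}(a)=\sum_uw_{uv}\big(p_{H-v-u}(a)-p_{H-v}(a)\big).$$
By induction on the number of vertices, the absolute values sum over $a\ne v$ to at most $\sum_uw_{uv}=1-p_H(v)$. The term $a=v$ adds $p_H(v)$. The second inequality follows from (1) and from the first inequality applied to $H-u$. ∎

### C.1 The types of neighboring vertices

An *up-move* from a vector $x$ replaces one coordinate $x_j$ by a larger symbol. The order is $\prec_{x_{j+1}}$ for $j<h$, and $-<+$ for $j=h$. *Down-moves* are defined likewise. The rate of a move is the rate of star $j$.

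Consider a left vertex of type $x$. The label $y$ of a given port equals $x$ or differs from it by one up-move, made with probability equal to its rate. This description has a total variation error $O(\delta^2)$.

Given $y$, the probability that the right endpoint has type $x'$ is
$$\Pr(y\mid x')\,\Pr(x')/\Pr(y)=(1+O(\delta))\Pr(y\mid x').$$
Right vertices use the reversed orders, so $x'$ arises from $y$ by the same rule, again with error $O(\delta^2)$.

Therefore, up to total variation error $O(\delta^2)$, a neighbor of a left vertex has the same type or differs by one up-move, made with *twice* its rate. For a right vertex, the same holds with down-moves.

Let $\sigma_j=2\sum_{i\le j-2}\eta_i$, and let $j'$ denote the level of the neighbor. A positive left vertex of level $j$ has only positive neighbors, by Lemma 7. The up-moves that change its level are:

- $0\to+$ at a coordinate $i\le j-2$, which gives level $i$;
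- possibly $+\to0$ at coordinate $j$, which gives level $j+1$.

Since $2\sum_{i\le j-2}\eta_i8^{i-j}\le\eta_j$, we obtain
$$\mathbb E\big[8^{j'-j}\big]\le1-\sigma_j+15\eta_j+O(8^h\delta^2).\tag{7}$$

For a positive right vertex of level $j\ge1$, the down-moves that change its level or sign are:

- $0\to-$ at a coordinate $i\le j-2$, with total probability $\sigma_j$;
- $0\to-$ and $0\to+$ at coordinate $j-1$, each with probability $8\eta_j$, the second giving a positive type of level $j-1$;
- at most two moves at coordinate $j$, with total probability at most $4\eta_j$.

Since $7\cdot8-8-4=44$, we obtain
$$\mathbb E\big[8^{j-j'}\,\mathbf 1_{\text{neighbor is positive}}\big]\ge1-\sigma_j+44\eta_j-O(8^h\delta^2).\tag{8}$$

Call a core vertex *typical* if it has $D$ distinct core neighbors and, for each level and sign, their fraction is within $D^{-1/3}$ of the probability given its type in the forest model. In that model the neighbors' types are independent given the type of the vertex. By Hoeffding's inequality, a vertex is atypical with probability $O(he^{-2D^{1/3}})+o(1)$ as $N\to\infty$. Also, the expected number of vertices with fewer than $D-1$ distinct core neighbors is $O_D(1/N)$.

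So, with probability at least $0.99$, there are at most $N/D^2$ atypical vertices and all core degrees are at least $D-1$. We assume this from now on. The event does not depend on $s$.

### C.2 The marginals on the cover are small

Assign a threshold to each positive vertex, according to its level $j$:
$$t_u=\frac{8^j}{\lambda m}\quad(u\text{ right}),\qquad\quad t_v=(1+\sigma_j-30\eta_j)\,\frac{m}{8^jD}\quad(v\text{ left}).$$
For a core edge with both ends positive, let $f_{uv}=\lambda t_ut_v$. Let $F(v)$ be the sum of $f$ over such edges at $v$.

We apply (7) and (8) to typical vertices. The errors are $O(8^h(\delta^2+hD^{-1/3}))$, which is $o(\eta_h)$ because $32^h\le D^{1/60}$. This gives
$$F(v)\le1-13\eta_h\quad(v\text{ left}),\qquad\quad F(u)\ge1+13\eta_h\quad(u\text{ right, of level at least }1).\tag{9}$$

Let $B_L$ be the set of positive left vertices with $p_v<t_v$, and let $B_R$ be the set of positive right vertices with $p_u>t_u$. A positive right vertex of level $0$ is an anchor, so $p_u\le1/(1+\lambda m)$ and $u\notin B_R$.

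Let $\zeta=2\cdot8^h/m$. For an edge between a positive left vertex $v$ and a positive right vertex $u$, Lemma 13 gives
$$w_{uv}\le(1+\zeta)f_{uv}\quad\text{if }v\in B_L,\ u\notin B_R,$$
$$w_{uv}\ge(1-\zeta)f_{uv}\quad\text{if }v\notin B_L,\ u\in B_R.$$

Sum the identity $p_v+\sum_uw_{uv}=1$ over $B_L$, and subtract its sum over $B_R$. The edges between $B_L$ and $B_R$ cancel, and all neighbors of $B_L$ are positive core vertices. Hence
$$|B_L|-|B_R|\le\sum_{v\in B_L}\big(t_v+(1+\zeta)F(v)\big)-\sum_{u\in B_R}(1-\zeta)F(u).$$
Here we dropped nonpositive terms and added $2\zeta f_{uv}\ge0$ for each edge between $B_L$ and $B_R$. Rearranging,
$$\sum_{v\in B_L}\big(1-t_v-(1+\zeta)F(v)\big)+\sum_{u\in B_R}\big((1-\zeta)F(u)-1\big)\le0 .$$

Both $t_v$ and $\zeta$ are $o(\eta_h)$. By (9), each typical vertex contributes at least $\eta_h$ to the left-hand side. Each atypical vertex contributes at least $-4\cdot8^h$. Therefore
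$$|B_L|+|B_R|\le\big(1+4\cdot8^h/\eta_h\big)\,N/D^2\le N/D .$$
By mirror symmetry, all but $2N/D$ vertices of $C$ have marginal at most $t^*=8^h/(\lambda m)$.

Since $C$ is a vertex cover,
$$\mathbb E|M|=|C|-\sum_{v\in C}p_v-\sum_{uv\subseteq C}w_{uv}.$$
The exceptional vertices contribute at most $2N/D$ to each of the two sums. The other vertices contribute at most $2Nt^*$ to the first. By Lemma 13, the edges among them contribute at most $2ND\lambda(t^*)^2$ to the second. Thus
$$|C|-ND^{-1/4}\le\mathbb E|M|\le|C|\qquad\text{for all }s\in[1/2,1].\tag{10}$$
This proves the claim about $E(G,\lambda)$ and $E(G',\lambda)$.

### C.3 From the matching size to the partition function

Let $\beta$ be the largest marginal of a core vertex, attained at $v$, and let $u$ be a core neighbor of $v$. By two applications of Lemma 13, the marginals in $G'-v-u$ of the other core neighbors of $u$ sum to at most $(D-1)\beta+2$. So, by (1),
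$$\frac1{p_{G'-v}(u)}\le\lambda(D-1)(\beta+\kappa),\qquad\text{where }\kappa=\frac{2m+2+1/\lambda}{D-1}.$$
The vertex $v$ has at least $D-1$ core neighbors, so (1) gives $1/\beta\ge1+1/(\beta+\kappa)$. It follows that $\beta\le\sqrt\kappa\le2D^{-1/8}$.

Let $J$ be the number of pendant edges in $M$. Counting covered vertices, $2|M|$ equals $J$ plus the number of covered core vertices. By (10) and the bound on $\beta$,
$$\mathbb EJ=2(|C|-N)+O(ND^{-1/8}).$$
Finally, $\frac{d}{ds}\log Z(s)=\mathbb EJ/s$. Integrating from $s=1/2$ to $s=1$ gives the formula for $\log Z(G',\lambda)-\log Z(G,\lambda)$. ∎
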